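# The uncertainty relation decides coexistence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two quantum effects coexist if and only if their intrinsic noises satisfy Robertson's uncertainty relation in every state. We turn this into a closed-form test, valid in every dimension, on the spectrum of a single operator. We then answer all three open questions of Gehér and Šemrl. Finally, we extend both of their main theorems to observables with any finite number of outcomes, and to all von Neumann factors. In particular, joint measurability alone determines a factor up to isomorphism or anti-isomorphism.

## 1. Introduction

Let $\mathcal M\subseteq B(H)$ be a von Neumann algebra. No separability is assumed, and "factor" excludes $\mathbb C$. An *effect* is an $A\in\mathcal M$ with $0\le A\le I$. Put
$$A^\perp=I-A,\qquad \Delta(A)=A-A^2,\qquad A_r=rA+\tfrac{1-r}2I\quad(0<r<1).$$
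An *observable* is a finite family $\mathsf A=(A_i)$ of effects with sum $I$. Observables $\mathsf A,\mathsf B$ are *compatible* if they are the marginals of an observable $(G_{ij})$ in $\mathcal M$. Effects *coexist*, written $A\sim B$, if $(A,A^\perp)$ and $(B,B^\perp)$ are compatible. Let $A^\sim$ be the set of effects coexisting with $A$, and $\mathcal C(\mathsf A)$ the set of observables compatible with $\mathsf A$.

We call $\mathsf B$ a *post-processing* of $\mathsf A$ if $B_j=\sum_ip_{ij}A_i$ for a stochastic matrix $p$. In that case $\mathcal C(\mathsf A)\subseteq\mathcal C(\mathsf B)$. Two observables are *equivalent* if each is a post-processing of the other.

### Previous results

- Closed-form criteria for coexistence are known for qubits [3, 17, 19]. They are also known for pairs in an algebra generated by two projections, which reduce to qubit blocks [9, 15].
- In any finite dimension, Wolf, Pérez-García and Fernández [18] proved that non-coexistence is equivalent to the possibility of violating the CHSH inequality. Their test maximises an eigenvalue over a continuous parameter.
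- Inequalities between commutators and noise operators are well known as *necessary* conditions [13, 16].
- For $B(H)$, Gehér and Šemrl [7] proved that $A^\sim$ determines a non-scalar $A$ up to complement, and classified the bijections preserving coexistence. Continuous preservers in finite dimensions are treated in [14].

The paper [7] closes with three questions. Do rank-one effects determine $A$ up to complement in infinite dimensions? Which sets $A^\sim$ are minimal there? And when is $A^\sim\subseteq B^\sim$?

### New results

**Theorem 1.** *For effects $A,B$ on any Hilbert space $H$, the following are equivalent.*

(a) *$A\sim B$ in $B(H)$.*

(b) *For every $\xi\in H$,*
$$|\langle[A,B]\xi,\xi\rangle|^2\le4\,\langle\Delta(A)\xi,\xi\rangle\,\langle\Delta(B)\xi,\xi\rangle .$$

(c) *$A\sim B$ in the von Neumann algebra generated by $A$ and $B$.*

The proof passes through a norm condition which, in finite dimensions, is a reformulation of the test in [18]. Recognising that condition as the uncertainty relation is the key to Theorem 3. The next theorem removes all optimisation from it.

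**Theorem 2.** *Let $A,B$ be effects with spectra in $(0,1)$, and put*
$$\Xi=AB^{-1}(I-A)(I-B)^{-1}.$$

(a) *$(A,B)$ lies in the norm interior of the set of coexistent pairs if and only if $\Xi$ has no spectrum in $(-\infty,0)$. Arbitrary effects $A,B$ coexist if and only if $(A_r,B_r)$ passes this test for all $r<1$.*

(b) *If $\dim H<\infty$, then $A\sim B$ if and only if every Jordan block of $\Xi$ with negative eigenvalue has even size.*

(c) *For qubits, $A\sim B$ if and only if $\operatorname{tr}\Xi\ge-2\sqrt{\det\Xi}$. For qutrits, write $\det(\Xi+xI)=x^3+c_1x^2+c_2x+c_3$. Then $A\not\sim B$ if and only if this real cubic has positive discriminant and $\min(c_1,c_2)<0$.*

Following Körner and Marton [12], call $A$ *less noisy* than $B$ if, for every finite ensemble of normal states, measuring $A$ yields at least as much mutual information about the ensemble label as measuring $B$. Theorems 3 and 4 answer the three questions of [7].

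**Theorem 3.** *For effects $A,B$ in a factor, the following are equivalent.*

(i) *$A^\sim\subseteq B^\sim$.*

(ii) *$B=\alpha A+\beta I$ and $\alpha^2\Delta(A)\le\Delta(B)$ for some real $\alpha,\beta$.*

(iii) *$A$ is less noisy than $B$.*

*Moreover, $A^\sim$ is minimal under inclusion if and only if $0,1\in\sigma(A)$.*

This order is not post-processing. For a nontrivial projection $P$, the effects $A=\frac12P$ and $B=\frac25I-\frac35A$ satisfy (ii). However, $B=\frac25A^\perp-\frac15A$ is not a convex combination of $0,I,A,A^\perp$.

**Theorem 4.** *If two effects in $B(H)$ coexist with the same rank-one effects, then they are equal, complementary, or both scalar.*

For an observable put $Z(\mathsf A)=\{\sum_ip_iA_i:0\le p_i\le1\}$.

**Theorem 5.** *In a factor, $\mathcal C(\mathsf A)\subseteq\mathcal C((B,B^\perp))$ if and only if $B\in Z(\mathsf A)$. Moreover,*
$$\mathcal C(\mathsf A)=\mathcal C(\mathsf B)\iff Z(\mathsf A)=Z(\mathsf B)\iff \mathsf A\text{ and }\mathsf B\text{ are equivalent}.$$

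**Theorem 6.** *Let $\mathcal M,\mathcal N$ be factors.*

(a) *Let $\phi$ be a bijection between their effects that preserves coexistence in both directions. Then $\phi$ maps scalars to scalars, and there is a Jordan $\ast$-isomorphism $J:\mathcal M\to\mathcal N$ with $\phi(A)\in\{J(A),J(A)^\perp\}$ for all non-scalar $A$.*

(b) *Let $\phi$ be a bijection between their observables that preserves compatibility in both directions. Then there is a Jordan $\ast$-isomorphism $J$ such that $\phi(\mathsf A)$ is equivalent to $(J(A_i))_i$ for all $\mathsf A$.*

Conversely, maps of these forms clearly preserve the relations. A Jordan $\ast$-isomorphism of factors is a $\ast$-isomorphism or a $\ast$-anti-isomorphism. On the effects of $B(H)$ it is conjugation by a unitary or antiunitary operator.

## 2. Proof of Theorem 1

Put $a=2A-I$, $b=2B-I$, $U=A+B-I$ and $V=A-B$. Since $a\cos\theta+ib\sin\theta=e^{i\theta}U+e^{-i\theta}V$, we may define
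$$\nu(a,b)=\max_\theta\|a\cos\theta+ib\sin\theta\|=\max_{|w|=1}\|U+wV\|.$$
For real $t$ let
$$W(t)=\Delta(A)-it[A,B]+t^2\Delta(B).$$
Expanding gives
$$4W(t)=(1+t^2)I-(a+itb)^*(a+itb).\tag{1}$$
The discriminant criterion for $t\mapsto\langle W(t)\xi,\xi\rangle$ now shows
$$\text{(b)}\iff W(t)\ge0\text{ for all }t\iff\nu(a,b)\le1.$$

**(a) implies $\nu\le1$.** Let $(G_{ij})_{i,j\in\{0,1\}}$ be an observable with $A=G_{11}+G_{10}$ and $B=G_{11}+G_{01}$. Then $U=G_{11}-G_{00}$ and $V=G_{10}-G_{01}$. For $|w|=1$,
$$|\langle(U+wV)\xi,\eta\rangle|\le\sum_{i,j}\|G_{ij}^{1/2}\xi\|\,\|G_{ij}^{1/2}\eta\|\le\|\xi\|\|\eta\|.$$

**$\nu\le1$ implies (c).** We adapt the Schur complement construction behind Ando's numerical radius theorem [1]. First suppose $\delta=1-\nu>0$.

Let $T$ be the self-adjoint tridiagonal operator on $\ell^2(\mathbb Z;H)$ with diagonal entries $I$ and off-diagonal entries alternately $U$ and $V$. The operator $T-I$ exchanges even and odd coordinates. Its off-diagonal block is $U\otimes1+V\otimes S$, with $S$ a bilateral shift, and has norm $\nu$. Hence $T$ and all its finite sections are at least $\delta I$.

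Consider the two sections of length $n+1$ whose first off-diagonal entries are $U$ and $V$. Let $X_n$ and $Y_n$ be their respective Schur complements onto the first coordinate. Then $X_n,Y_n\ge\delta I$ and
$$X_0=Y_0=I,\qquad X_{n+1}=I-UY_n^{-1}U,\qquad Y_{n+1}=I-VX_n^{-1}V.$$
By induction both sequences decrease. Their strong limits $X,Y\ge\delta I$ lie in the von Neumann algebra generated by $A,B$, and satisfy $X=I-UY^{-1}U$ and $Y=I-VX^{-1}V$. Define positive operators
$$G_{11},\,G_{00}=\tfrac14(Y\pm U)Y^{-1}(Y\pm U)=\tfrac14(I+Y-X\pm2U),$$
$$G_{10},\,G_{01}=\tfrac14(X\pm V)X^{-1}(X\pm V)=\tfrac14(I+X-Y\pm2V).$$
Their sum is $I$, while $G_{11}+G_{10}=A$ and $G_{11}+G_{01}=B$.

If $\nu=1$, apply this to $(A_r,B_r)$ and take a weak operator cluster point as $r\to1$. Finally, (c) trivially implies (a). ∎

We will use the following consequences without comment.

- Coexistence does not depend on the ambient von Neumann algebra.
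- A projection coexists exactly with the effects that commute with it. Hence $A^\sim$ contains all effects of a factor only when $A$ is scalar.
- The set $A^\sim$ is convex and norm closed.

## 3. Proof of Theorem 2

The key identity is
$$(B^{-1}+itA^{-1})\,W(t)=A^{-1}(\Xi+t^2I)\,B^\perp(A+itB).\tag{2}$$
Indeed, both sides expand to
$$B^{-1}\Delta(A)+it(I-B^{-1}AB)+t^2(I-A^{-1}BA)+it^3A^{-1}\Delta(B).$$
For real $t$, the operators $B^{-1}+itA^{-1}$ and $A+itB$ have positive invertible real parts, so they are invertible. Thus $W(t)$ is invertible exactly when $-t^2\notin\sigma(\Xi)$.

**(a)** On pairs of self-adjoint operators, $\nu$ is a norm with $\max(\|a\|,\|b\|)\le\nu\le\|a\|+\|b\|$. Coexistent pairs correspond to its closed unit ball, so interior pairs are those with $\nu<1$.

By (1) and $\|b\|<1$, we have $\nu<1$ if and only if every $W(t)$ is positive and invertible. Since $W(0)$ is positive and invertible, continuity makes this equivalent to invertibility of every $W(t)$. The assertion about arbitrary effects follows from $\nu(ra,rb)=r\nu(a,b)$.

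**(b)** By Rellich's theorem [11, §II.6], $W(t)$ is diagonalised by a real-analytic family of unitaries, with real-analytic eigenvalues $\mu_j(t)$. Each $\mu_j(0)$ is positive. So $W\ge0$ on $\mathbb R$ if and only if all zeros of all $\mu_j$ have even order.

The exponents in the local Smith form of an analytic matrix function are unchanged under multiplication by invertible analytic matrices. At $t_0\ne0$, the nonzero exponents for $W$ are the orders of the zeros of the $\mu_j$. For $\Xi+t^2I$ they are the sizes of the Jordan blocks of $\Xi$ at $-t_0^2$. By (2) the two lists agree.

**(c)** Put $p(x)=\det(\Xi+xI)$. Since $B^{-1}+itA^{-1}=B^{-1}(A+itB)A^{-1}$, identity (2) gives
$$\det W(t)=\det\Delta(B)\,p(t^2).$$
Hence $p$ is real and $p(0)>0$.

Each $\mu_j$ is positive at $0$ and for large $t$, so it has an even number of positive zeros, counted with multiplicity. The total number is at most $\dim H\le3$. Therefore at most one $\mu_j$ has a positive zero.

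By (1), $W(-t)\ge0$ if and only if $W(t)\ge0$. Consequently $A\sim B$ if and only if $p\ge0$ on $(0,\infty)$. For a quadratic this is the stated inequality. For a cubic it fails exactly when $p$ has two distinct positive roots, which is the stated condition. ∎

## 4. Rank-one tests: proof of Theorem 4

For an effect $A\in B(H)$, put $q_A(\xi)=\|A^{-1/2}\xi\|^2$ on $\operatorname{ran}A^{1/2}$, and $q_A=\infty$ elsewhere. Here $A^{-1/2}\xi$ is the preimage of least norm. This form determines $A$, since
$$\langle A\eta,\eta\rangle=\sup_{\xi\ne0}|\langle\xi,\eta\rangle|^2/q_A(\xi).$$
In particular, proportional forms come from proportional effects.

Let $P_\xi$ be the projection onto a unit vector $\xi$. By [2, Theorem 4] and [7, Corollary 2.7],
$$A\sim sP_\xi\iff s\le\tau_A(\xi):=\frac1{q_A(\xi)}+\frac1{q_{A^\perp}(\xi)},$$
and $\tau_A(\xi)\le1$. For later use, take $A=\operatorname{diag}(a_1,a_2)$ with $a_1\ne a_2$, and $c=|\xi_1|^2\in(0,1)$. Direct computation gives
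$$\tau_A(\xi)=1-c(1-c)\frac{(a_1-a_2)^2}{m(1-m)},\qquad m=(1-c)a_1+ca_2.\tag{3}$$

Now let $A,B$ be as in Theorem 4. Only scalars coexist with all rank-one projections, so we may assume both are non-scalar. Let $q_1,\dots,q_4$ be the forms of $A,A^\perp,B,B^\perp$, and let $D_j$ be the subspace where $q_j$ is finite. Then
$$1/q_1+1/q_2=1/q_3+1/q_4\quad\text{on }H\setminus\{0\}.\tag{4}$$
Thus $D_1\cup D_2=D_3\cup D_4$. Also $D_1+D_2=D_3+D_4=H$.

A polynomial identity between Hermitian forms that holds off two proper subspaces holds everywhere. To see this, restrict to lines $\xi+s\eta$ with $\eta$ outside both subspaces.

Suppose first that $D_1,D_2\ne H$. A subspace contained in a union of two subspaces lies in one of them. So, after replacing $B$ by $B^\perp$ if necessary, $D_1=D_3$ and $D_2=D_4$. By (4), $q_1=q_3$ on $D_1\setminus D_2$, hence on $D_1$. Thus $A=B$.

Otherwise we may assume $D_2=D_4=H$. There are three cases.

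- **Both $D_1$ and $D_3$ are proper.** Then $q_2=q_4$ off their union, hence everywhere. So $A=B$.
- **Exactly one is proper, say $D_1$.** Then $1/q_2=1/q_3+1/q_4$ off $D_1$, hence on $H\setminus\{0\}$. This forces $A=0$, which was excluded.
- **Neither is proper.** Restrict to a finite-dimensional subspace on which non-proportional forms among the $q_j$ remain non-proportional. There the $q_j$ are positive definite, hence irreducible real polynomials, and
$$(q_1+q_2)q_3q_4=(q_3+q_4)q_1q_2.$$
Since $A$ is non-scalar, $q_1$ is not proportional to $q_2$. So it divides $q_3$ or $q_4$, and we may assume $q_1=\lambda q_3$. Then (4) reads $(1-\lambda)q_2q_4=q_1(q_2-q_4)$. As $A$ and $B$ are non-scalar, $q_1$ divides neither $q_2$ nor $q_4$. Hence $\lambda=1$ and $A=B$. ∎

## 5. Reduction to matrices

Every factor $\mathcal M$ has a faithful irreducible representation, not necessarily normal. Choose a nonzero projection $e$ that is finite if $\mathcal M$ is semifinite, and countably decomposable otherwise. Then $e\mathcal Me$ is simple. Every nonzero ideal meets it nontrivially and so contains $e$. Thus any irreducible representation not annihilating $e$ is faithful.

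In Sections 5–7 we let $\mathcal M$ act in such a representation on a space $K$. For $B(H)$, take $K=H$. Write $X_F$ for the compression of $X$ to a finite-dimensional subspace $F\subseteq K$.

**Lemma 7.** *Every observable on $F$ compatible with $\mathsf A_F$ is the compression of an observable in $\mathcal M$ compatible with $\mathsf A$. Consequently, the inclusions $\mathcal C(\mathsf A)\subseteq\mathcal C(\mathsf B)$ and $A^\sim\subseteq B^\sim$ each pass to compressions.*

*Proof.* Let $(G_{ik})$ be an observable on $F$ with $\sum_kG_{ik}=(A_i)_F$. Fix $i$ and put $L=A_i^{1/2}F$. The quadratic forms $A_i^{1/2}\xi\mapsto\langle G_{ik}\xi,\xi\rangle$ are well defined on $L$ and sum to the squared norm. They therefore define an observable $(D_k)$ on $L$.

By Kadison's transitivity theorem [10], there are self-adjoint $T_k\in\mathcal M$ with $T_k|_L=D_k^{1/2}$. Put $S=\sum_kT_k^2$ and $R=\max(S,1)^{-1/2}$. The positive operators $RT_k^2R$ restrict to $D_k$ on $L$ and have sum at most $I$. Add the defect, which vanishes on $L$, to one of them. This gives an observable $(\widetilde D_{ik})_k$ in $\mathcal M$.

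The observable $(A_i^{1/2}\widetilde D_{ik}A_i^{1/2})_{i,k}$ has first marginal $\mathsf A$ and compression $(G_{ik})$. Its second marginal is the required lift. The last assertion follows because compression preserves compatibility. ∎

## 6. Proof of Theorem 3

If $B$ is scalar, all three conditions hold. If only $A$ is scalar, all three fail. So assume both are non-scalar. For real $\alpha,\beta$ put
$$\ell(u)=(\alpha u+\beta)(1-\alpha u-\beta)-\alpha^2u(1-u).$$
This function is *affine*. If $B=\alpha A+\beta I$, then $\Delta(B)-\alpha^2\Delta(A)=\ell(A)$.

**(ii)⇒(i).** We have $[B,C]=\alpha[A,C]$ for every $C$. Apply Theorem 1.

**(i)⇒(ii).** Suppose $\xi,\eta\in K$ are orthonormal and $\langle A\xi,\eta\rangle=0$. On their span $F$, the projection $P_\xi$ commutes with $A_F$. By Lemma 7 it coexists with $B_F$, so $\langle B\xi,\eta\rangle=0$. Hence
$$B\xi\in\operatorname{span}\{\xi,A\xi\}\qquad(\xi\in K).$$

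Take any $F$ with $A_F$ non-scalar, and an orthonormal eigenbasis $(e_j)$ of $A_F$. Taking $\xi=e_j$ shows that $B_F$ is diagonal. Taking $\xi=\sum_je_j$ then gives $B_F=\alpha A_F+\beta I$. The coefficients are real and unique, so they do not change when $F$ is enlarged. Therefore $B=\alpha A+\beta I$, with $\alpha\ne0$.

Now let $F$ be two-dimensional with $A_F$ non-scalar. Lemma 7 gives $\tau_{A_F}\le\tau_{B_F}$. By (3), this says $\ell(m)\ge0$ for all $m$ strictly between the eigenvalues of $A_F$. Thus $\ell(A)_F=\ell(A_F)\ge0$. Every vector lies in such an $F$, because $A$ is non-scalar. Hence $\ell(A)\ge0$.

**(ii)⇔(iii).** Let $h$ be the binary entropy. For an ensemble $(w_k,\omega_k)$, the mutual information obtained from $A$ is
$$h\Big(\sum_k w_k\omega_k(A)\Big)-\sum_k w_kh(\omega_k(A)).$$
So, as in the classical case [4], (iii) says that $\omega\mapsto h(\omega(A))-h(\omega(B))$ is concave on normal states.

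By strict concavity of $h$, this forces $\omega(B)=\omega'(B)$ whenever $\omega(A)=\omega'(A)$. Thus every Hermitian normal functional annihilating $I$ and $A$ annihilates $B$. It follows that $B=\alpha A+\beta I$.

Given such a relation, the second derivative of $h(u)-h(\alpha u+\beta)$ has the sign of $-\ell(u)$. So concavity is equivalent to $\ell\ge0$ on the convex hull of $\sigma(A)$, that is, to $\ell(A)\ge0$.

**Equality.** If $A^\sim=B^\sim$ with $A,B$ non-scalar, then (ii) in both directions gives $\ell(A)=0$, so $\ell\equiv0$. Hence $\beta,\alpha+\beta\in\{0,1\}$ and
$$B\in\{A,A^\perp\}.\tag{5}$$

**Minimality.** Suppose $0,1\in\sigma(A)$ and $C^\sim\subseteq A^\sim$. By (ii), $C$ is a nonconstant affine function of $A$, and $\Delta(C)$ is at most a multiple of $\Delta(A)$. That function therefore maps $\{0,1\}$ into $\{0,1\}$, so $C\in\{A,A^\perp\}$.

Conversely, any non-scalar effect can be written $A=u\widehat A+v\widehat A^\perp$, where $u,v\in[0,1]$ and $\widehat A$ is an effect with $0,1\in\sigma(\widehat A)$. Then $\widehat A^\sim\subseteq A^\sim$. By (5) the inclusion is strict unless $0,1\in\sigma(A)$. Scalars are clearly not minimal. ∎

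## 7. Proof of Theorem 5

If $B\in Z(\mathsf A)$, then $(B,B^\perp)$ is a post-processing of $\mathsf A$, which gives the inclusion.

For the converse, first work in finite dimensions. Fix a Hermitian matrix $X$. For each $i$, choose an orthonormal basis $(e_{ik})_k$ in which $A_i^{1/2}XA_i^{1/2}$ has constant diagonal. The discrete Fourier transform of an eigenbasis will do.

The observable $R_{ik}=A_i^{1/2}P_{e_{ik}}A_i^{1/2}$ refines $\mathsf A$. It is therefore compatible with $\mathsf A$, and hence with $(B,B^\perp)$. Each $R_{ik}$ has rank at most one, so $B=\sum p_{ik}R_{ik}$ with $p_{ik}\in[0,1]$. Thus
$$\operatorname{tr}XB\le\sum_{i,k}(\operatorname{tr}XR_{ik})_+=\sum_i(\operatorname{tr}XA_i)_+=\max_{C\in Z(\mathsf A)}\operatorname{tr}XC.$$
Since $X$ was arbitrary, $B\in Z(\mathsf A)$.

In a general factor, Lemma 7 now shows that the compact sets $\{p\in[0,1]^n:B_F=\sum_ip_i(A_i)_F\}$ are nonempty. They decrease as $F$ grows, so they have a common point. This proves the first assertion.

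It follows that
$$\mathcal C(\mathsf A)\subseteq\mathcal C(\mathsf B)\ \Longrightarrow\ Z(\mathsf B)\subseteq Z(\mathsf A).\tag{6}$$

It remains to recover $\mathsf A$ from $Z(\mathsf A)$. Deleting zero effects and merging proportional ones gives an equivalent observable, which we call *reduced*, with the same set $Z$. For reduced $\mathsf A$, consider the support function $f\mapsto\sum_if(A_i)_+$ of $Z(\mathsf A)$ on the dual of its real span. It fails to be differentiable exactly on the distinct hyperplanes $f(A_i)=0$. Across a generic point of the $i$th hyperplane, its gradient jumps by $\pm A_i$. Positivity fixes the sign. So $Z(\mathsf A)$ determines the reduced observable up to relabelling. ∎

## 8. Proof of Theorem 6

We use three published results.

- **Gehér–Šemrl** [7, Theorem 1.3]: part (a) holds for $\mathcal M=\mathcal N=M_2(\mathbb C)$.
- **Harding–Navara** [8, Theorem 4.1]: every isomorphism between the posets of Boolean subalgebras of two orthomodular lattices is induced by an isomorphism of those orthomodular lattices.
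- **Dye** [6]: every orthoisomorphism between the projection lattices of von Neumann algebras without type $\mathrm I_2$ summand extends to a Jordan $\ast$-isomorphism.

The last two are combined as in [5].

### Part (a)

Let $\Gamma(\mathcal M)$ be the set of classes $[A]=\{A,A^\perp\}$ of non-scalar effects. Define $[B]\preceq[A]$ by $A^\sim\subseteq B^\sim$. By (5) this is a partial order. The given map preserves scalars and, again by (5), induces a bijection $\phi:\Gamma(\mathcal M)\to\Gamma(\mathcal N)$ preserving $\sim$ in both directions. We show that every such bijection is induced by a Jordan $\ast$-isomorphism.

**Step 1: lines and projections.** The *line* of $A$ consists of the classes of non-scalar effects in $\operatorname{span}\{I,A\}$. It has greatest element $[\widehat A]$. By Theorem 3, two classes lie on the same line exactly when they have a common upper bound. So $\phi$ preserves lines.

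We claim that a non-scalar $A$ is a projection if and only if the classes coexisting with it form a union of lines. For a projection this is clear, since coexistence is commutation.

If $A$ is not a projection, we may pass to $A^\perp$ if necessary and find spectral points $0<\lambda<\mu$. Let $e$ be the spectral projection of $[\lambda/2,1]$. Then $Ae$ is non-scalar in the factor $e\mathcal Me$, so some projection $Q\le e$ does not commute with $A$. Thus $Q\not\sim A$. However, $\frac\lambda2Q\le A$, so $\frac\lambda2Q\sim A$. This proves the claim.

Hence $\phi$ preserves classes of projections, and commutation between them, in both directions.

**Step 2: the Jordan isomorphism.** A factor is $M_2(\mathbb C)$ exactly when no two distinct classes of nontrivial projections commute. In that case, lift $\phi$ to a bijection of effects and apply [7]. From now on assume that neither factor is $M_2(\mathbb C)$.

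If $P,Q$ are commuting projections, their bicommutant within the projection lattice is the Boolean algebra they generate, because all corners of a factor have trivial centre. So a nonempty, complement-closed set of commuting projections is a Boolean subalgebra exactly when it contains the bicommutant of each pair of its members.

Therefore $\phi$, extended by fixing $\{0,I\}$, induces an isomorphism of the posets of Boolean subalgebras. Harding–Navara and Dye give $J$ with $\phi[P]=[J(P)]$ for all nontrivial projections. Composing with $J^{-1}$, we may assume that $\mathcal N=\mathcal M$ and that $\phi$ fixes every $[P]$. We must show that $\phi$ is the identity.

**Step 3: multiples of projections.** Give the line of a projection $P$ the coordinates
$$[uP+vP^\perp]\longmapsto\frac{\big(u(1-u),\,v(1-v)\big)}{(u-v)^2}.$$
By Theorem 3, this is an order-reversing embedding into $[0,\infty)^2$ with the product order. It is onto. Indeed, given $(x,y)$, the polynomial $z(1-z)+xz+y(1-z)$ has roots $z_0\le0$ and $z_1\ge1$, and $(P-z_0I)/(z_1-z_0)$ has coordinates $(x,y)$.

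The points on the two axes are exactly those whose lower sets in the quadrant are chains. So $\phi$ preserves or interchanges the axes. Write $P(x)=P/(1+x)$, which has coordinates $(x,0)$. We obtain
$$\phi[P(x)]=[\widetilde P(g_P(x))]\qquad(x>0),$$
where $\widetilde P\in\{P,P^\perp\}$ and $g_P$ is an increasing bijection of $(0,\infty)$.

Let $\mathcal D\subseteq\mathcal M$ be a copy of $M_2(\mathbb C)$ with unit $e$. For a rank-one projection $p$ of $\mathcal D$, put $\bar p=e\widetilde p\in\{p,e-p\}$. Each of $p(x)$ and $\widetilde p(x)$ is scalar on $I-e$. So, by Theorem 1, its coexistence with an effect commuting with $e$ is decided on $e$ alone.

For rank-one projections $p,q\in\mathcal D$ with $c=\operatorname{tr}pq\in(0,1)$, formula (3) gives
$$p(x)\sim q(y)\iff xy\ge c.$$
Since $\phi$ preserves coexistence,
$$g_p(x)\,g_q(c/x)=\operatorname{tr}\bar p\bar q\in\{c,1-c\}\qquad(x>0).\tag{7}$$

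For any $p_1,p_2$ there is a $q$ with $\operatorname{tr}p_1q=\operatorname{tr}p_2q=\frac12$: take a Bloch vector orthogonal to both of theirs. By (7), all the $g_p$ with $p\in\mathcal D$ equal one function $g$.

Taking $c=x^2$ gives $g(x)^2\in\{x^2,1-x^2\}$ for $0<x<1$. As $g$ is continuous and increasing, $g(x)=x$ there. Taking $c=\frac12$ extends this to all $x>0$.

Now (7) says $\operatorname{tr}\bar p\bar q=\operatorname{tr}pq$. So when $c\notin\{0,\frac12,1\}$, the map $p\mapsto\bar p$ either fixes both $p$ and $q$ or complements both. Any two rank-one projections are in this position relative to some third one. Hence either $\bar p=p$ throughout $\mathcal D$, or $\bar p=e-p$ throughout $\mathcal D$.

**Step 4: finite spectrum.** Let $A=\sum_{i=1}^na_iP_i$ have exactly $n\ge3$ spectral points, and write $\phi[A]=[B]$. Since $A$ and $B$ commute with the same projections, $B=\sum b_iP_i$.

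For $i\ne j$, choose equivalent nonzero subprojections of $P_i$ and $P_j$. A partial isometry between them generates a copy $\mathcal D$ of $M_2(\mathbb C)$. Its unit $e$ commutes with $A$ and $B$, and
$$Ae=\operatorname{diag}(a_i,a_j),\qquad Be=\operatorname{diag}(b_i,b_j).$$
Step 3 gives $Ae\sim p(x)\iff Be\sim\bar p(x)$ for all $p$ and $x$. If $\bar p=e-p$, apply the anti-automorphism $X\mapsto(\operatorname{tr}X)e-X$ of $\mathcal D$ to the right-hand side. In either case Theorem 4 yields
$$(b_i,b_j)\in\{(a_i,a_j),\ (1-a_i,1-a_j),\ (a_j,a_i),\ (1-a_j,1-a_i)\}.$$

Thus $|b_i-b_j|=|a_i-a_j|$ for all $i,j$. After replacing $B$ by $B^\perp$ if necessary, $b_i=a_i+\gamma$ for a constant $\gamma$. If $\gamma\ne0$, the list forces $\gamma=1-a_i-a_j$ for all $i\ne j$, which is impossible for $n\ge3$. So $\phi[A]=[A]$.

**Step 5: all effects.** The effects in Step 4 form a norm-dense set $\mathcal F$ of effects. To see this, approximate by an effect with finite spectrum, refine its spectral partition to at least three projections, and perturb the coefficients.

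Let $\phi[A]=[B]$. Then $A^\sim\cap\mathcal F=B^\sim\cap\mathcal F$. Suppose the closed convex set $A^\sim$ has nonempty interior in the self-adjoint part of $\mathcal M$. Then
$$A^\sim=\overline{A^\sim\cap\mathcal F}\subseteq B^\sim.$$
So $B^\sim$ also has nonempty interior, and symmetry gives equality.

Hence $\phi$ fixes $[C_r]$ for every non-scalar $C$ and every $r<1$, because the criterion $\nu\le1$ shows that $\frac12I$ is interior to $(C_r)^\sim$. For arbitrary $A$ with $\phi[A]=[B]$, convexity and closedness now give
$$C\sim A\iff C_r\sim A\text{ for all }r\iff C_r\sim B\text{ for all }r\iff C\sim B.$$
By (5), $[A]=[B]$. This proves (a).

### Part (b)

Define $\mathsf B\sqsubseteq\mathsf A$ by $\mathcal C(\mathsf A)\subseteq\mathcal C(\mathsf B)$. By Theorem 5, this is a partial order on equivalence classes, and $\phi$ induces an order isomorphism. The least class consists of the scalar observables.

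**Claim.** *A non-scalar class contains a two-outcome observable if and only if it is not a minimal upper bound of a finite set of strictly smaller classes.*

Suppose $\mathsf A$ is not equivalent to a two-outcome observable. Its finitely many two-outcome coarse-grainings are strictly smaller than $\mathsf A$. Let $\mathsf C\sqsubseteq\mathsf A$ be an upper bound for them. By (6) and convexity, $Z(\mathsf C)=Z(\mathsf A)$. So $\mathsf C$ is equivalent to $\mathsf A$, and $\mathsf A$ is a minimal upper bound.

Conversely, let $\mathsf A=(A,A^\perp)$ with $A$ non-scalar, and let $\mathsf B$ be strictly smaller. By (6) and the linear independence of $A$ and $A^\perp$, we have $B_j=p_jA+q_jA^\perp$ for probability vectors $p,q$. The number $\delta=\sum_j\min(p_j,q_j)$ is positive, since otherwise $\mathsf B$ would be equivalent to $\mathsf A$. Put $w_j=\min(p_j,q_j)/\delta$. For $0<\varepsilon<\delta$,
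$$B_j=(p_j-\varepsilon w_j)A+(q_j-\varepsilon w_j)A^\perp+\varepsilon w_jI.$$
Thus $\mathsf B$ is a post-processing of
$$\mathsf A^\varepsilon=\big((1-\varepsilon)A,\ (1-\varepsilon)A^\perp,\ \varepsilon I\big).$$
This is a post-processing of $\mathsf A$ that is reduced and has three outcomes, so it is strictly smaller than $\mathsf A$. One small $\varepsilon$ works for any finite collection of such $\mathsf B$. The claim follows.

Hence $\phi$ restricts to a bijection $\Gamma(\mathcal M)\to\Gamma(\mathcal N)$ preserving coexistence in both directions. By the proof of (a), this restriction is induced by a Jordan $\ast$-isomorphism $J$. By Theorem 5, $Z(\mathsf A)$ consists exactly of the effects $B$ with $(B,B^\perp)\sqsubseteq\mathsf A$. Therefore $Z(\phi(\mathsf A))=J(Z(\mathsf A))$, and Theorem 5 shows that $\phi(\mathsf A)$ is equivalent to $(J(A_i))_i$. ∎
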